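\documentclass[10pt,twoside]{article}

\usepackage{amsmath,amssymb,amsfonts}

\def\itemn#1{\item[\hspace{0.6mm} {\rm (#1)}]}
\renewcommand{\tilde}{\widetilde}

\newtheorem{definition}{Definition}[section]
\newenvironment{defi}{\begin{definition}\rm}{\end{definition}}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemm}[definition]{Lemma}
\newtheorem{coro}[definition]{Corollary}
\newtheorem{theo}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}
\newenvironment{rema}{\begin{remark}\rm}{\end{remark}}
\newtheorem{example}[definition]{Example}
\newenvironment{exam}{\begin{example}\rm}{\end{example}}
\newenvironment{proo}{{\flushleft \bf Proof :}}{\hfill $\square$ \vspace{5mm}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}

\def\clC{{\cal C}} \def\clH{{\cal H}} \def\clM{{\cal M}} \def\clO{{\cal O}}
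\def\bA{\mathbb{A}} \def\bD{\mathbb{D}} \def\bF{\mathbb{F}}
\def\bG{\mathbb{G}} \def\bR{\mathbb{R}} \def\bZ{\mathbb{Z}}
\def\sep{{\rm sep}}

\begin{document}

\begin{center}
{\bf \Large Good reduction of Galois covers,\\[2mm]
symmetric differentials and Hurwitz stacks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\par\vspace{7mm}\par
\footnotesize
\noindent {\bf Abstract}: we show that an \'etale cover with bad reduction produces a
symmetric differential on the special fibre. We deduce that, for every finite group and
in large genus, the Hurwitz stack is the N\'eron model of its generic fibre, and we obtain
a congruence for the number of covers of the generic curve in characteristic $p$.
\normalsize

\section{Introduction}

Whoever reduces an \'etale Galois cover modulo a prime $p$ has to decide whether it
remains \'etale. If $p$ does not divide the order of the Galois group $G$, Grothendieck's
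specialization theorem says that it does, after an extension of the ground field
(\cite{SGA1}, X). Otherwise it may not. The specialization map of fundamental groups then
has a kernel, about which little is known.

This difficulty is most visible on Hurwitz stacks. They are \'etale over the moduli stack
of curves, but at the primes dividing $|G|$ they need not be finite over it. Their study in
mixed characteristic was the motivation for Romagny's construction of fixed points and
quotients of stacks \cite{Ro}. For covers of degree $p$, the missing points have been
described by Abramovich--Romagny \cite{AR} and Hippold \cite{Hi}. Criteria for good
reduction were given by Raynaud \cite{Ra}, Wewers \cite{We2} and Obus \cite{Ob}, for groups
with cyclic Sylow $p$-subgroups.

Our aim is to give criteria which hold for all finite groups. Write $q$ for the order of a
Sylow $p$-subgroup of $G$. Section~2 contains two preparatory lemmas. In section~3 we prove
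that, in any dimension, a $G$-cover with bad reduction gives rise to a nonzero symmetric
differential of degree at most $q(q-1)$ on the special fibre (theorem~\ref{theoSym}). In
particular {\em the specialization map is an isomorphism as soon as the special fibre has
no symmetric differentials} (corollary~\ref{coroSp}).

Curves have many differentials, but the
total space of a versal family of large genus has few, and section~4 exploits this. For
$g\ge q^4$ we prove that the Hurwitz stack of pointed tame $G$-covers has the N\'eron
mapping property. As a consequence, {\em the $G$-covers of any curve of genus $g$ in
characteristic $p$ are exactly the covers in characteristic $0$ which are fixed by the
monodromy of its versal deformation} (theorem~\ref{theoNeron}). We also show that their
number, for the generic curve, is given modulo $p^{\lfloor g/q^4\rfloor}$ by Frobenius'
formula restricted to the characters of defect zero (theorem~\ref{theoCount}).

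The construction of section~3 adapts an idea of Abbes and Saito \cite{AS}, \cite{Sa}: on a
neighbourhood of the diagonal of critical radius, a cover reduces to an isogeny of the
tangent space. For abelian covers, differential forms of this kind go back to Kato
\cite{Ka}. We need the construction relative to the base ring, and with a bound on the
inseparability of the forms, so we give it in full. Over the complex numbers, symmetric
differentials were related to the fundamental group in \cite{BKT}. The use of the
Kodaira--Spencer map in large genus is inspired by Landesman--Litt \cite{LL}.

\par\vspace{2mm}\par

\noindent \emph{Notations}.
We fix a complete discrete valuation ring $R$, with fraction field $K$ of any
characteristic and algebraically closed residue field $k$ of characteristic $p>0$. The
finite group $G$ and the integer $q$ are as above. Torsors need not be connected. Smooth
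schemes and stacks are taken of finite type. A \emph{symmetric differential} of degree
$m>0$ is a global section of $\Sym^m\Omega^1$. We view it as a function on the tangent
bundle which is a homogeneous polynomial of degree $m$ on each fibre.

\section{Preliminaries}

\begin{defi}
Let $X$ be a smooth Deligne--Mumford stack over $R$ and $Y$ a $G$-torsor over $X_K$. We say
that $Y$ has \emph{potentially good reduction} if there is a finite extension $K'/K$, with
valuation ring $R'$, such that $Y_{K'}$ extends to a $G$-torsor over $X_{R'}$. Otherwise
$Y$ has \emph{bad reduction}.
\end{defi}

We shall test this property on polydiscs. Let $V$ be a smooth equidimensional affinoid over
a complete algebraically closed field. We denote by $\clO^\circ(V)$ its ring of power-bounded
functions and by $\tilde V$ its canonical reduction. The \emph{formal fibre} of a closed
point of $\tilde V$ is its preimage in $V$. We use three standard facts.
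\begin{trivlist}
\itemn{F1} Formal fibres are connected \cite{Bo}.
\itemn{F2} A flat affine formal model of $V$ with reduced special fibre is equal to
$\Spf \clO^\circ(V)$ \cite{BLR}.
\itemn{F3} If $X$ is smooth over $R$ and $Y\to X_K$ is finite \'etale, then after a finite
extension of $K$ the normalization of $X$ in $Y$ has reduced special fibre \cite{BLR}.
\end{trivlist}

\begin{lemm} \label{lemmRed}
{\rm (i)} Let $P\to V$ be a $G$-torsor which is trivial on the formal fibre of a closed
point $v\in \tilde V$. Then $\Spec\clO^\circ(P)\to\Spec\clO^\circ(V)$ is a $G$-torsor over
a neighbourhood of $v$.

\noindent {\rm (ii)} A $G$-torsor over the open unit polydisc which is trivial on the closed
polydisc of radius $r<1$ is trivial on a strictly larger one.
\end{lemm}

\begin{proo}
(i) By (F1), the formal fibre of a point of $\tilde P$ above $v$ lies in a single sheet of
the trivial torsor. So this point has trivial stabilizer. The points of
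$\Spec\clO^\circ(P)$ with nontrivial inertia form a closed set, whose image is closed and
misses $v$. Since $\clO^\circ(V)=\clO^\circ(P)^G$, we have a torsor over the complement
(\cite{CHR}, th.~1.3).

(ii) Let $e$ be the idempotent which cuts out one sheet over the polydisc of radius $r$.
Choose a function $e'$, defined over a larger polydisc, with $|e'-e|<1$. The supremum norm
is continuous in the radius, so $|e'^2-e'|<1$ over a polydisc of some radius $r'>r$. There,
the iterates of $e'$ under $u\mapsto 3u^2-2u^3$ converge to an idempotent extending $e$.
Its support is a section.
\end{proo}

In situation (i), the special fibre of this torsor is called the \emph{reduction} of $P$.
By (F2), it commutes with pullback and with extension of the ground field.

The reductions that we shall meet are of a very special type. Let $\kappa$ be an
algebraically closed field of characteristic $p$, and $N$ a finite group of linear forms on
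$\bA^n_\kappa$. Let $Z(N)$ be the torsor under $\Hom(N,\bF_p)$ defined by the equations
$y_i^p-y_i=\omega_i(t)$, where $(\omega_i)$ is an $\bF_p$-basis of $N$. Distinct linear
forms have distinct classes in $H^1(\bA^n,\bF_p)$. Hence $Z(N)$ is connected, and $N$ is
the set of linear forms $\omega$ such that $y^p-y=\omega(t)$ splits over $Z(N)$.

\begin{lemm} \label{lemmTransl}
A $G$-torsor $P$ over $\bA^n_\kappa$ which is isomorphic to all its translates is induced
from $Z(N)$, for a unique $N$, through an embedding $\Hom(N,\bF_p)\subset G$. In particular
$|N|\le q$.
\end{lemm}

\begin{proo}
Let $\Gamma\subset G$ be the monodromy group. By Bertini's theorem (\cite{Jo}, 6.3) it is
also the monodromy group over a general line $\ell$. Let $Z$ be a component of $P|_\ell$.
Every translation of $\ell$ lifts to $P|_\ell$, hence to $Z$ after composing with an element
of $G$. Thus the smooth affine curve $Z$ has an infinite group of automorphisms of finite
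exponent. Only $\bA^1$ and $\bG_m$ have infinitely many automorphisms, and
$\kappa^\times\rtimes\bZ/2\bZ$ has no such subgroup. So $Z\simeq\bA^1$. The group $\Gamma$
acts freely on it, hence by translations, and it is an elementary abelian $p$-group.

It remains to see that each nonzero element of
$\Hom(\Gamma,\bF_p)\subset H^1(\bA^n,\bF_p)$ is the class of a linear form. Represent it by
a polynomial $f$ none of whose monomials is a $p$-th power. Translations permute the finite
set $\Hom(\Gamma,\bF_p)$. So $f(t+s)-f(t)$ has class zero for all $s$ in a subgroup of
finite index of $\kappa^n$, which is Zariski dense. A polynomial $\sum c_\beta t^\beta$ has
class zero if and only if $\sum_j c_{p^j\beta}^{1/p^j}=0$ for all $\beta$ not divisible
by $p$. This is a closed condition, so it holds for generic $s$. That is,
$$
\Delta:=f(t+s)-f(t)-f(s)=h^p-h
$$
for some $h\in\overline{\kappa(s)}[t]$ vanishing at $t=0$. As a power series in $t$ we have
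$h=-\sum_{i\ge 0}\Delta^{p^i}$, so $h\in\kappa[s,t]$.

Let $f_d$ be the top homogeneous part of $f$. The part of total degree $d$ of $\Delta$ is
either zero or the top part of $h^p$. In both cases its derivatives vanish, so
$(\partial_if_d)(t+s)=(\partial_if_d)(t)$ for all $i$. If $d\ge 2$ this forces
$\partial_if_d=0$, and $f_d$ is a $p$-th power, contrary to our choice. Hence $d=1$.
\end{proo}

\section{The differentials attached to a cover}

We first work locally. Call \emph{chart} an affine $R$-scheme $X$ with connected, nonempty
special fibre, together with an \'etale map $x=(x_1,\dots,x_n):X\to\bA^n_R$. Let $X$ be a
chart, $F$ the function field of $X_k$, and $\pi:Y\to X_K$ a $G$-torsor.

We fix a complete algebraically closed extension $L$ of $K$ with residue field $k$ and value
group $\bR_{>0}$. Let $X^a$ be the affinoid generic fibre of the formal completion of
$X\otimes\clO_L$, and let $Y^a$ be its preimage, with reduction $\tilde Y$. The group $G$ is
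transitive on the geometric fibres of the finite map $\tilde Y\to X_k$.

A \emph{point} of $X$ will mean an element $a\in X(\clO_{L'})$, where $L'$ is a complete
algebraically closed extension of $L$. Its reduction $\tilde a$ is a geometric point of
$X_k$. We call $a$ \emph{generic} if $\tilde a$ lies over the generic point. The functions
$x_i-x_i(a)$ identify the formal fibre of $\tilde a$ with the open unit polydisc over $L'$.
Inside it we have the open and closed polydiscs $D^-(a,r)$ and $D(a,r)$. They do not depend
on the coordinates.

Let $\partial^{[\alpha]}$ be the divided derivatives with respect to $x$. They act on
$\clO(Y)$, since $\pi$ is \'etale. Writing $\|\cdot\|$ for the supremum norm on $Y^a$, we set
$$
\rho(Y)=\sup\big\{\,r\le 1\ :\ \|\partial^{[\alpha]}\varphi\|\,r^{|\alpha|}\to 0
\mbox{ for all }\varphi\in\clO(Y)\,\big\}.
$$

\begin{lemm} \label{lemmRadius}
We have $\rho(Y)>0$, and $Y$ is trivial on $D^-(a,\rho(Y))$ for every point $a$. If $a$ is
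generic, $Y$ is not trivial on any larger open polydisc centred at $a$. If $\rho(Y)=1$, then
$Y$ has potentially good reduction.
\end{lemm}

\begin{proo}
The torsor is trivial on $D^-(a,r)$ if and only if the series
$\sum(\partial^{[\alpha]}\varphi)(y)\,t^\alpha$ converge for $|t|<r$, for all $\varphi$ and
all $y$ above $a$. For $\psi\in\clO(Y)$ we have $\max_y|\psi(y)|\le\|\psi\|$. Equality holds
if $a$ is generic, because both sides are computed from the coefficients of the
characteristic polynomial of $\psi$, and $X_k$ is integral. This proves the two assertions on
triviality. The implicit function theorem at a generic point gives $\rho(Y)>0$.

If $\rho(Y)=1$, lemma~\ref{lemmRed}(i) shows that $G$ acts freely on $\tilde Y$. By (F2) and
(F3), after a finite extension of $K$ the scheme $\tilde Y$ is the special fibre of the
normalization of $X$ in $Y$. This normalization is therefore a torsor.
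\end{proo}

Now fix a nonzero $\varpi\in L$ whose absolute value $\rho$ satisfies $\rho\le\rho(Y)$ and
$\rho<1$. For $t$ in the closed unit polydisc $\bD^n$, let $a+\varpi t$ be the point of
$D(a,\rho)$ with coordinates $x(a)+\varpi t$. This identifies the reduction of $D(a,\rho)$
with the tangent space of $X_k$ at $\tilde a$. Since $\rho<1$, a morphism of charts induces
its tangent map on these reductions. In particular the identification does not depend on the
coordinates.

The formal fibres of $D(a,\rho)$ are polydiscs $D^-(a',\rho)$, on which $Y$ is trivial. By
lemma~\ref{lemmRed}(i), the restriction of $Y$ to $D(a,\rho)$ has a reduction $P_a$, which is
a $G$-torsor over the whole tangent space.

\begin{prop} \label{propForms}
Up to isomorphism, $P_a$ depends only on $\tilde a$. It is induced from $Z(N(\tilde a))$ for
a group $N(\tilde a)$ of cotangent vectors at $\tilde a$, of order at most $q$. Let
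$N\subset\Omega^1_{X_k}\otimes\bar F=\bar F^n$ be the group attached to the geometric generic
point.
\begin{trivlist}
\itemn{i} The group $N$ is stable under $\Aut(\bar F/F)$. If $\rho=\rho(Y)$, it is nonzero.
\itemn{ii} Let $\clO\subset\bar F$ be a valuation ring containing $\clO(X_k)$, and let
$\tilde a$ be its centre. Then $N\subset\clO^n$, and the reduction of $N$ is $N(\tilde a)$.
\itemn{iii} For an $R$-morphism $h:X'\to X$ from another chart, we have
$\rho(h^*Y)\ge\rho(Y)$. The group attached to $h^*Y$ at $\tilde a'$, with the same $\varpi$,
is $h^*N(h(\tilde a'))$.
\itemn{iv} If $\omega=(\omega_1,\dots,\omega_n)\in N$, then the $\omega_i^q$ are separable
over $F$.
\end{trivlist}
\end{prop}

\begin{proo}
Let $Q$ be the pullback of $Y$ by the map $Y^a\times\bD^n\to X^a$,
$(y,t)\mapsto\pi(y)+\varpi t$. The Taylor series
$\sum\partial^{[\alpha]}\varphi\cdot(\varpi t)^\alpha$ define a section of $Q$ over
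$Y^a\times\{|t|<1\}$. By lemma~\ref{lemmRed}(i), $Q$ has a reduction $\tilde Q$ over an open
set $U\subset\tilde Y\times\bA^n$ containing $\tilde Y\times\{0\}$. For $y$ above $a$ we have
\begin{equation} \label{EQ1}
P_a|_{U_{\tilde y}}\simeq\tilde Q_{\tilde y}.
\end{equation}
A torsor on affine space is determined by its restriction to a dense open set. Moreover $G$
is transitive on the points $\tilde y$ above $\tilde a$. Hence $P_a$ depends only on
$\tilde a$. But $a+\varpi s$ has the same reduction as $a$, and $P_{a+\varpi s}$ is the
translate of $P_a$ by $\tilde s$. So lemma~\ref{lemmTransl} applies and defines $N(\tilde a)$.

(i) The group $\Aut(\bar F/F)$ permutes the points of $\tilde Y(\bar F)$ above the geometric
generic point, so it preserves $N$ by (\ref{EQ1}). If $N=0$, then $Y$ is trivial on
$D(a,\rho)$ for $a$ generic. Lemmas~\ref{lemmRed}(ii) and~\ref{lemmRadius} then give
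$\rho<\rho(Y)$.

(ii) Lift the $\clO$-point of $X_k$ to $\tilde Y$. We obtain a torsor $\tilde Q_\clO$ over an
open set $U_\clO\subset\bA^n_\clO$ which meets the closed fibre. Thus $Z(N)$ is unramified at
the Gauss valuation of $\bar F(t)$. Suppose that some $\omega\in N$ is not integral. Write
$\omega=c^{-p}\omega'$, with $c$ in the maximal ideal and $\omega'$ integral of nonzero
reduction. With $z=cy$, the equation $y^p-y=\omega(t)$ becomes $z^p-c^{p-1}z=\omega'(t)$. Its
residue extension is inseparable, a contradiction.

So $Z(N)$ extends over $\bA^n_\clO$. The induced $G$-torsor agrees generically with
$\tilde Q_\clO$, hence everywhere on the normal scheme $U_\clO$. We restrict to the closed
fibre and apply (\ref{EQ1}).

(iii) The morphism $h$ sends $D^-(a',r)$ into $D^-(h(a'),r)$, which gives the inequality.
Reduction commutes with pullback, which gives the rest.

(iv) Suppose first that $n=1$. Let $a$ be generic and $y$ above $a$. Let $E$ be the function
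field of the component of $\tilde Y$ containing $\tilde y$. The inseparable degree of $E/F$
divides $|G|$, hence $q$. So it is enough to show that $N\subset E^\sep$.

Choose $z\in\clO^\circ(Y^a)$ reducing to a separating element of $E$. Then $z-z(y)$ is a
coordinate on the formal fibre of $\tilde y$. On this fibre $\pi$ is a finite map of open
discs, given by the Taylor series of $x$ with respect to $z$. The coefficients of this series
lie in the completed residue field of $y$ over $L$, whose own residue field is $E$.

The preimage of $D(a,\rho)$ is a disjoint union of closed discs. The one containing $y$ has a
coordinate $u=(z-z(y))/c$ with $c\in L$. Hence a component of $P_a$ is an \'etale map
$\bA^1\to\bA^1$ of the form $t=\Phi(u)$, with $\Phi\in E[u]$. For $\omega\in N$ nonzero,
there is a polynomial $\psi$ with
$$
\psi^p-\psi=\omega\,\Phi .
$$
The roots of $\Phi$ are simple, so they lie in $E^\sep$, and $\psi$ maps them into $\bF_p$.
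Since $\deg\psi<\deg\Phi$, interpolation gives $\psi\in E^\sep[u]$. Therefore
$\omega\in E^\sep$.

For general $n$, let $q'$ be the least power of $p$ such that all the
$b_i=\omega_i^{q'}$ are separable over $F$, and suppose that $q'>q$. The $b_i$ are regular
on some connected scheme $S$ \'etale over $X_k$. Take $s\in S(k)$ and a nonzero $\xi\in k^n$.
The line through $x(s)$ with direction $\xi$ lifts to $\bA^n_R$. It cuts out a smooth
$R$-curve in $X$, and a smooth connected curve $\ell\subset S$ through $s$.

Apply (ii) at the generic point of $\ell$, then (iii) and the case $n=1$. We find that
$(\sum b_i\xi_i^{q'})^{q/q'}$ is separable over $k(\ell)$. So $\sum b_i\xi_i^{q'}$ is a
$p$-th power on $\ell$, and differentiation gives
$$
\sum_{i,j}\xi_i^{q'}\xi_j\,(\partial_jb_i)(s)=0 .
$$
This holds for all $\xi$ and $s$, and the monomials $\xi_i^{q'}\xi_j$ are distinct. So all
the $\partial_jb_i$ vanish. The $b_i$ are then $p$-th powers in $k(S)$, against the
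minimality of $q'$.
\end{proo}

Let $\Sigma$ be a nonempty subset of $N\setminus\{0\}$ stable under $\Aut(\bar F/F)$, and put
\begin{equation} \label{EQ2}
s_\Sigma=\prod_{\omega\in\Sigma}\omega^q .
\end{equation}
This is a nonzero polynomial of degree at most $q(q-1)$ on the generic tangent space. Its
coefficients are separable over $F$ by (iv) and are invariant, so they lie in $F$. They are
integral over $\clO(X_k)$ by (ii). As $X_k$ is normal, $s_\Sigma$ is a symmetric differential
on all of $X_k$.

\begin{theo} \label{theoSym}
Let $X$ be a smooth Deligne--Mumford stack over $R$ with connected special fibre. If some
$G$-torsor over $X_K$ has bad reduction, then
$$
H^0(X_k,\Sym^m\Omega^1_{X_k})\ne 0\qquad\mbox{for some } m \mbox{ with } 0<m\le q(q-1).
$$
\end{theo}

\begin{proo}
Cover $X_k$ by finitely many charts \'etale over $X$. An \'etale map of charts is an
isomorphism on formal fibres and preserves generic points, so it preserves $\rho(Y)$. Since
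$X_k$ is irreducible, $\rho(Y)$ is the same on all the charts. If it were equal to $1$, the
normalization of $X$ in $Y$ would be a torsor after a finite extension of $K$, by
lemma~\ref{lemmRadius}. So we may take $|\varpi|=\rho(Y)<1$. Then $N\ne 0$, and the
differentials $s_{N\setminus\{0\}}$ on the charts glue by proposition~\ref{propForms}(iii).
\end{proo}

\begin{coro} \label{coroSp}
Let $X$ be a smooth proper $R$-scheme with connected special fibre. If $X_k$ has no nonzero
symmetric differential, then the specialization map $\pi_1(X_{\bar K})\to\pi_1(X_k)$ is an
isomorphism.
\end{coro}

\begin{proo}
The map is surjective (\cite{SGA1}, X). Every Galois \'etale cover of $X_{\bar K}$ is defined
over a finite extension of $K$, and it has potentially good reduction by the theorem. So the
map is injective.
\end{proo}

\begin{exam}
If $q=1$ the range for $m$ is empty, and we recover Grothendieck's theorem. For $p=q=2$, let
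$X$ be a lifting to characteristic $0$ of an Enriques surface. Its K3 cover has bad reduction
when $X_k$ is classical or supersingular. These are exactly the cases where $X_k$ carries a
nonzero $1$-form (\cite{Il}, II.7.3).
\end{exam}

\section{Hurwitz stacks}

We fix $g\ge 2$, $n\ge 0$, and nontrivial conjugacy classes $c_1,\dots,c_n$ of $G$, whose
elements have orders $e_1,\dots,e_n$ prime to $p$. We also fix compatible roots of unity of
order prime to $p$ in the ring of Witt vectors $W=W(k)$. Let $\clM$ be the stack over $W$ of
smooth curves $C$ of genus $g$ with marked points $x_0,\dots,x_n$. To such a curve we attach
the stack $\clC$ obtained by extracting an $e_i$-th root of $x_i$ for each $i\ge 1$. It is a
smooth proper Deligne--Mumford stack over the base.

The \emph{Hurwitz stack} $\clH$ classifies curves in $\clM$ together with a $G$-torsor over
$\clC$ which has monodromy $c_i$ at $x_i$ and is trivialized at $x_0$. The morphism
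$\clH\to\clM$ is representable, \'etale and separated, and it is finite in characteristic $0$
(see \cite{SGA1}, XIII, and \cite{We1}). Its fibre over a geometric point $C$ is denoted
$H(C)$. It is the set of homomorphisms
$$
\pi_1^{\rm tame}(C\setminus\{x_1,\dots,x_n\},x_0)\longrightarrow G
$$
which send the generator of inertia at $x_i$ into $c_i$.

We shall apply section~3 to the total space of a family of curves. The next lemma says that
its symmetric differentials of low degree vanish along the fibres.

\begin{lemm} \label{lemmKS}
Let $\clC$ be as above, over an algebraically closed field, and let $T$ be a vector bundle
containing $T_\clC$ as a subbundle. Suppose that the map $H^1(\clC,T_\clC)\to H^1(\clC,T)$
has rank at most $c$. If $g\ge m^2(c+1)$, then every $s\in H^0(\clC,\Sym^mT^\vee)$ vanishes
on $T_\clC$.
\end{lemm}

\begin{proo}
Suppose that it does not. In this proof, points are taken distinct from the $x_i$. At a point
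$x$, a simple pole in the direction of $T_\clC$ defines a class in $H^1(\clC,T)$. The span of
all these classes is generated by those attached to the points of a reduced divisor $D$ of
degree at most $c$. So for $x\notin D$ there is a section $v_x$ of $T(D+x)$ whose polar part
at $x$ is a nonzero vector of $T_\clC$. Then $f_x=s(v_x)$ is a rational function on $C$ with
poles bounded by $mD+mx$. For all but finitely many $x$, its pole at $x$ has order
exactly~$m$.

Choose one such function, and write it as a $p^j$-th power of a function $\varphi$ with
$d\varphi\ne 0$. The polar divisor $P$ of $\varphi$ has degree at most $m(c+1)$. For general
$x$, the function
$$
f_x\cdot(\varphi-\varphi(x))^{m-1}
$$
has a simple pole at $x$, and its other poles are bounded by $D'=mD+(m-1)P$. By the residue
theorem, a regular $1$-form on $C$ which vanishes on $D'$ vanishes at $x$. As $x$ is general,
such a form is zero. Hence $g\le\deg D'<m^2(c+1)$, a contradiction.
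\end{proo}

\begin{theo} \label{theoExt}
Let $B$ be a smooth $R$-scheme with connected special fibre, and $B\to\clM$ a morphism over
$W$. Let $c$ be the dimension of the cokernel of the tangent map of $B_k\to\clM_k$ at the
generic point. If $g\ge q^4(c+1)$, then every lifting $B_K\to\clH$ extends uniquely to a
lifting $B\to\clH$.
\end{theo}

\begin{proo}
Let $f:X\to B$ be the family of stacky curves, and $Y$ the torsor over $X_K$ given by the
lifting. Suppose that $Y$ has bad reduction. The stack $X_k$ is generically a scheme, with
function field $F$ say. As in theorem~\ref{theoSym} we obtain a nonzero group $N$ of forms
over $\bar F$. Let $\Sigma$ be a single orbit of $\Aut(\bar F/F)$ in $N\setminus\{0\}$. Then
$s=s_\Sigma$ is a nonzero symmetric differential on $X_k$, of degree $m<q^2$.

Let $\clC$ be the geometric generic fibre of $X_k\to B_k$, and let $T$ be the restriction to
$\clC$ of the tangent bundle of $X_k$. The kernel of $H^1(\clC,T_\clC)\to H^1(\clC,T)$ is the
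image of the Kodaira--Spencer map. The space
$H^1(\clC,T_\clC)=H^1(C,T_C(-x_1-\dots-x_n))$ is a quotient of the tangent space of $\clM_k$,
so this image has codimension at most $c$. By lemma~\ref{lemmKS}, $s$ vanishes on $T_\clC$.

One of the linear factors in (\ref{EQ2}) therefore vanishes on the relative tangent line.
This line is defined over $F$ and the factors are conjugate, so all of them do. Thus $s$ is a
section of the subbundle $f^*\Sym^m\Omega^1_{B_k}$. Since $f_*\clO_{X_k}=\clO_{B_k}$, we get
$s=f^*x_0^*s$.

On the other hand $x_0^*Y$ is trivial. By proposition~\ref{propForms}(iii), $x_0^*$ kills
$N(\tilde a)$ for every point $\tilde a$ of the section. By~\ref{propForms}(ii), the value of
$s$ at $\tilde a$ is a product of elements of $N(\tilde a)$. So $x_0^*s=0$, whence $s=0$, a
contradiction.

So $Y$ extends over $X_{R'}$ for some finite extension $R'$. The trivialization at $x_0$
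extends because $B_{R'}$ is normal, and the monodromy classes are locally constant. This gives
a lifting $B_{R'}\to\clH$. As $\clH\to\clM$ is separated, a lifting over an $R$-flat scheme
is determined by its generic fibre. This gives both uniqueness and descent from $R'$ to $R$.
\end{proo}

\subsection{Fixed points}

Let $C_0\in\clM(k)$ be any pointed curve, and let $\Lambda$ be the strict henselization of
$\clM$ at $C_0$. Let $C$ be the geometric generic fibre of the curve over $\Lambda$. It has
characteristic $0$, so $H(C)$ is known from topology. The group
$\Gamma=\pi_1(\Spec\Lambda[1/p])$ acts on it.

\begin{theo} \label{theoNeron}
Suppose that $g\ge q^4$.
\begin{trivlist}
\itemn{i} The stack $\clH$ is the N\'eron model of its generic fibre: for every smooth
morphism $B\to\clM$ from a scheme, restriction is a bijection
$\Hom_\clM(B,\clH)\to\Hom_\clM(B[1/p],\clH)$.
\itemn{ii} The specialization map of tame fundamental groups induces a bijection
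$H(C_0)\simeq H(C)^\Gamma$.
\end{trivlist}
\end{theo}

\begin{proo}
Assertion (i) is local on $B$, and it is theorem~\ref{theoExt} with $R=W$ and $c=0$. Since
$\clH\to\clM$ is \'etale, $H(C_0)$ is its set of sections over $\Lambda$. Since it is finite
\'etale in characteristic $0$, $H(C)^\Gamma$ is its set of sections over $\Lambda[1/p]$. Now
$\Spec\Lambda$ is a limit of schemes \'etale over $\clM$, so (ii) follows from (i).
\end{proo}

\begin{rema}
Nothing is assumed on $C_0$, which may for instance have $p$-rank zero, nor on the structure
of $G$. However, for a given curve the theorem only sees the finite quotients whose Sylow
$p$-subgroups have order at most $g^{1/4}$. It does not determine the whole kernel of the
specialization map. We do not claim that the constant $q^4$ is optimal.
\end{rema}

\subsection{The number of covers}

Let $h_0$ and $h_p$ be the cardinalities of $H(C)$ for the geometric generic curve in
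characteristic $0$ and $p$ respectively. Frobenius' formula (\cite{LZ}, appendix) reads
$$
h_0=\sum_\chi h(\chi),\qquad\qquad
h(\chi)=|G|\left(\frac{|G|}{\chi(1)}\right)^{2g-2}\prod_{i=1}^n\frac{|c_i|\,\chi(c_i)}{\chi(1)},
$$
where $\chi$ runs through the irreducible complex characters of $G$. Recall that $\chi$ has
\emph{defect zero} if $p$ does not divide $|G|/\chi(1)$.

\begin{theo} \label{theoCount}
Put $\nu=\lfloor g/q^4\rfloor$. Then
$$
h_p\;\equiv\;h_0\;\equiv\sum_{\chi\ \mathrm{of\ defect\ zero}}h(\chi)\pmod{p^\nu}.
$$
\end{theo}

\begin{proo}
The numbers $|c_i|\chi(c_i)/\chi(1)$ are algebraic integers, and the set of characters of
positive defect is stable under Galois conjugation. So these characters contribute an integer
divisible by $p^{2g-2}$. This gives the second congruence.

For the first we may assume $\nu\ge 1$. Let $U$ be an affine scheme \'etale over $\clM$, with
connected nonempty special fibre of function field $F$. By (F3), there is a finite extension
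$R$ of $W$ such that the normalization $U'$ of $U_R$ in $\clH\times_\clM U_K$ has reduced
special fibre. Let $A$ be the strict henselization of $U_R$ at the generic point of $U_k$.
Then $U'\times_{U_R}\Spec A$ is the disjoint union of the spectra of discrete valuation rings
$A_j$, finite over $A$ with ramification index $1$. The degree $d_j$ of $A_j$ is that of its
residue extension $E_j/F^\sep$. So it is a power of $p$, and $\sum d_j=h_0$.

Suppose that $d_j<p^\nu$. As $U'_k$ is reduced, the generic point of $U'_k$ corresponding to
$j$ has a neighbourhood $B\subset U'$ which is smooth over $R$, with connected special fibre.
The number $c$ of theorem~\ref{theoExt} is the dimension of $\Omega^1_{E_j/F^\sep}$. Hence
$p^c\le d_j$ and $c+1\le\nu$. So the tautological lifting $B_K\to\clH$ extends to $B$, and we
obtain a morphism $\Spec A_j\to\clH\times_\clM\Spec A$. The target is \'etale over the strictly
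henselian ring $A$, so this morphism factors through a section. Therefore $d_j=1$, and $j$
comes from a section of $\clH$ over $A$.

There are exactly $h_p$ such sections, and they give distinct indices $j$ because
$\clH\to\clM$ is separated. All the other $d_j$ are divisible by $p^\nu$.
\end{proo}

\begin{exam}
Take $n=0$ and $G=\SL_2(\bF_q)$, whose Sylow $p$-subgroups have order $q$. The only character
of defect zero is the Steinberg character. So the generic curve $C$ of genus $g$ in
characteristic $p$ satisfies
$$
\big|\Hom\big(\pi_1(C),\SL_2(\bF_q)\big)\big|\;\equiv\;q\,(q^2-1)^{2g-1}
\pmod{p^{\lfloor g/q^4\rfloor}}.
$$
\end{exam}

\begin{exam}
The exponent of $p$ in the congruence cannot grow faster than linearly in $g$. Indeed, for
$q=2$ the group above is $\mathfrak S_3$, and we can count directly. The generic curve is
ordinary, so there are $2^g$ homomorphisms to $\bZ/2\bZ$. The trivial one has $3^{2g}$
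liftings to $\mathfrak S_3$, and each of the others has $3^{2g-1}$. Thus
$h_2=2\cdot 3^{2g-1}+2^g\cdot 3^{2g-1}$, and the first term is the contribution of the
Steinberg character.
\end{exam}

\end{document}
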